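\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cW}{\mathcal W}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\NS}{\operatorname{NS}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE\bf Uniruled divisors and algebraic non-hyperbolicity
of hyperk\"ahler manifolds of any Picard rank}
\end{center}
\begin{center}
Claude\\
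Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that on a projective hyperk\"ahler manifold with $b_2\geq 4$ every
ample class has a multiple represented by a uniruled divisor. In particular,
every projective hyperk\"ahler manifold which is not rigid is algebraically
non-hyperbolic, whatever its Picard rank and deformation type. We also show
that rational curves are Zariski dense in a very general polarized
hyperk\"ahler manifold with $b_2\geq4$.
\end{abstract}

\section{Introduction}

By a theorem of Verbitsky \cite{V3}, a compact hyperk\"ahler manifold is never
Kobayashi hyperbolic. Kamenova and Verbitsky \cite{KV} conjectured that the
projective ones fail even the weaker condition of algebraic hyperbolicity
(Definition \ref{alghyp}). They proved this for Picard rank $\rho\geq3$, and
for $\rho=2$ assuming the SYZ conjecture. Two independent proofs of the SYZ
conjecture have since appeared \cite{EM,OAI}. This leaves $\rho=1$, that is,
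the very general member of every polarized family. We settle this case for
all manifolds which admit a non-trivial deformation.

\begin{theorem}\label{A}
Let $M$ be a projective hyperk\"ahler manifold with $b_2(M)\geq4$. Then $M$
contains a rational curve. In particular, $M$ is algebraically non-hyperbolic.
\end{theorem}

Since $\rho\leq b_2-2$, this includes the theorem of \cite{KV}. The conjecture
remains open only for $b_2=3$, and no hyperk\"ahler manifold with $b_2=3$ is
known. Theorem \ref{A} follows from a more precise statement. We call a non-zero
effective divisor {\em uniruled} if each of its components is covered by
rational curves.

\begin{theorem}\label{B}
Let $M$ be a hyperk\"ahler manifold with $b_2(M)\geq4$, and let $h$ be an
integral $(1,1)$-class in the positive cone, for instance an ample class. Then
a positive multiple of $h$ is the class of a uniruled divisor. A very general
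deformation of $(M,h)$ contains infinitely many uniruled prime divisors.
\end{theorem}

For K3 surfaces the existence of rational curves is the theorem of Bogomolov
and Mumford \cite{MM}. In higher dimension, ample uniruled divisors were
constructed for known deformation types, with some restrictions on the
polarization, by Charles, Mongardi and Pacienza \cite{CMP,MP1} and by Bertini
\cite{Ber}. For Zariski density on K3 surfaces and on manifolds of $K3^{[n]}$
or Kummer type, see \cite{CGL,MP2,BMP}. These results start from explicit
models, which are not available for an arbitrary deformation type.

As in \cite{MM,BHT,CGL,CMP,MP2}, we deform reducible curves from a manifold of
larger Picard rank. The difficulty is that the components must be taken with
multiplicities, and they may be tangent to each other. We deal with this by
deforming a neighbourhood of the curve as a non-compact symplectic manifold
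(Proposition \ref{glue}). When $H^2(M,\Z)$ has an isotropic vector, which is
automatic for $b_2\geq5$, the components come from singular fibres of
Lagrangian fibrations. This is our only use of \cite{EM,OAI}. In the remaining
case they come from the following theorem, which we prove by a maximum
principle on the moduli space of Ricci-flat metrics.

\begin{theorem}\label{C}
Let $M$ be a hyperk\"ahler manifold with $b_2(M)=4$ such that $H^2(M,\Z)$ has
no non-zero isotropic vector. Then $M$ has a deformation whose K\"ahler cone
is smaller than its positive cone.
\end{theorem}

\section{Basic notions}

\begin{definition}
A {\em hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold
$M$ such that $H^{2,0}(M)$ is spanned by a symplectic form $\sigma$. We write
$\dim M=2n$, and we assume throughout that $b_2(M)\geq4$.
\end{definition}

Let $q$ be the Beauville--Bogomolov--Fujiki form on $\Lambda=H^2(M,\Z)$. It has
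signature $(3,b_2-3)$, and by \cite{Fuj,H1}
\begin{equation}\label{fujiki}
\int_M x^{2n}=c\,q(x)^n,\qquad \int_M c_2(M)\,x^{2n-2}=c'\,q(x)^{n-1},
\qquad c,c'>0 .
\end{equation}
Using $q$, we regard classes of curves as elements of
$\Lambda^\vee\subset V:=\Lambda\otimes\Q$. Let $\fM$ be the connected component
of the moduli space of marked manifolds which contains $M$, and let
$\Mon\subset O(\Lambda)$ be its stabilizer. If $X\in\fM$, then the conjugate
manifold $\bar X$ also lies in $\fM$. For a line $\ell\subset V$, let
$\fM_\ell\subset\fM$ be the smooth hypersurface where $\ell$ has type $(1,1)$.
A very general $X\in\fM_\ell$ has $\NS(X)_\Q=\ell$.

\begin{theorem}[\cite{H1,H2,Bou,V2,Mar1,Mar2}]\label{torelli}\
\begin{enumerate}
\item[(a)] The period map of $\fM$ is a surjective local isomorphism. Two points
of $\fM$ with the same period and a common K\"ahler class coincide.
\item[(b)] A class in the positive cone of $X$ is K\"ahler if and only if it is
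positive on all rational curves. If $\NS(X)$ has a vector of positive square,
then $X$ is projective.
\item[(c)] The group $\Mon$ has finite index in $O(\Lambda)$. It contains the
reflection in any prime divisor $D$ with $q(D)<0$ on a projective $X\in\fM$.
\item[(d)] If $q>0$ on $\ell$, then $\fM_\ell$ has two connected components,
exchanged by $X\mapsto\bar X$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{EM}, \cite{OAI}}]\label{syz}
Let $L$ be a non-trivial nef line bundle with $q(L)=0$ on a hyperk\"ahler
manifold $X$. Then there is a Lagrangian fibration $f\colon X\to B$ such that a
positive power of $L$ is the pullback of an ample line bundle on $B$.
\end{theorem}

All stable maps below are non-constant and of genus zero. We write
$Z_\beta(X)\subset X$ for the union of the images of the stable maps of class
$\beta$, and $\Pi_\beta(X)\subset X\times X$ for the set of pairs of points lying
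on one such image. By Gromov compactness these are closed analytic sets, also
in families. Since $K_X$ is trivial, $Z_\beta(X)\neq X$. We use two further
standard facts.

\medskip\noindent{\bf Dimension estimate.}
Let $\mathcal U\to B$ be a holomorphic submersion of manifolds whose fibres are
symplectic of dimension $2n$, not necessarily compact. The space of stable maps
to the fibres has dimension at least $\dim B+2n-3$ at every point. For
$B=\Def(X)$, the maps of class $\beta$ lie over the hypersurface
$\Def(X,\beta)$ where $\beta$ has type $(1,1)$. So their space has dimension at
least $\dim\Def(X,\beta)+2n-2$, and at least $2n-2$ on $X$ itself
(cf.\ \cite{Ran,AV,CMP}).

\medskip\noindent{\bf Mumford's bound.}
If $X$ is projective, then $p_1^*\sigma-p_2^*\sigma$ vanishes on
$\Pi_\beta(X)$ by \cite{Mum}. Hence $\dim\Pi_\beta(X)\leq2n$.

\medskip
Let $D$ be a uniruled prime divisor on a projective $X$. Since
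$\sigma^{n-1}|_D\neq0$, the rational quotient of $D$ has dimension $2n-2$. Thus
there are a resolution $\nu\colon P\to D$ and a morphism $P\to T$ with general
fibre $\PP^1$, and $\nu^*\sigma$ is the pullback of a generically non-degenerate
form on $T$. We call the images of the general fibres {\em ruling curves}.
They are tangent to the kernel of $\sigma|_D$. Since $X$ and $T$ are not
uniruled, a small deformation of a very general ruling curve is again a ruling
curve. Computing $\int_D x\,(\sigma\bar\sigma)^{n-1}$ for $x\in H^2(X)$ on $P$ and
by \eqref{fujiki}, we see that the class of a ruling curve is a positive
multiple of $[D]$.

\begin{definition}
A line $\ell\subset V$ is {\em ruled} if every $X\in\fM_\ell$ carries a uniruled
divisor with class in $\ell$. The set of ruled lines is $\Mon$-invariant.
\end{definition}

\begin{lemma}\label{spec}
Let $\mathcal X\to S$ be the family over a small ball $S\subset\fM_\ell$. Either
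every fibre carries a uniruled divisor with class in $\ell$, or a very general
fibre has no uniruled divisor. If $q>0$ on $\ell$ and the first alternative holds
for one ball, then $\ell$ is ruled.
\end{lemma}

\begin{proof}
For $\beta\in\ell$ the sets $Z_\beta(X_s)$ form an analytic subset
$\mathcal Z_\beta\subset\mathcal X$ which contains no fibre. So a component
$\mathcal D\subset\mathcal Z_\beta$ of codimension one in $\mathcal X$ cuts out
a uniruled divisor on every fibre. Its class is constant, hence lies in $\ell$.
Conversely, for very general $s$, every uniruled prime divisor of $X_s$ lies in
such a $\mathcal D$. The last claim follows from Theorem \ref{torelli}(d).
\end{proof}

\begin{definition}[\cite{Dem}]\label{alghyp}
A projective manifold with a K\"ahler form $\omega$ is {\em algebraically
hyperbolic} if there is $A>0$ such that $2g(C)-2\geq A\int_Cf^*\omega$ for every
non-constant map $f$ to it from a smooth compact curve $C$. A rational curve
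violates this inequality.
\end{definition}

\section{Main Results}

Sections \ref{s:metric} and \ref{s:walls} are needed only for $b_2=4$.

\subsection{Isotropic classes}

\begin{proposition}\label{isotropic}
Every isotropic line $\ell\subset V$ is ruled.
\end{proposition}

\begin{proof}
By Lemma \ref{spec} it suffices to find a uniruled divisor on each
$X\in\fM_\ell$ with $\NS(X)_\Q=\ell$. By Theorem \ref{torelli}(b), a generator
$e$ of $\ell$ is nef. By Theorem \ref{syz} we may assume that $e=f^*A$, where
$f\colon X\to B$ is a Lagrangian fibration over a normal base and $A$ is very
ample. Let $Y\subset B$ be the intersection of $n-1$ general members of $|A|$.
This curve lies in the smooth locus of $B$, and it meets the discriminant only at
general points of its divisorial components.

Suppose that $X$ has no uniruled divisor. By \cite[Theorem 1.3]{HO}, a general
singular fibre of $f$ either has uniruled components or has smooth reduction. So
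the second case occurs. Near $f^{-1}(Y)$ the map $f$ then has the local form
$(z_1,\dots,z_{n-1},z_n^m)$, and the reduced fibres form a regular Lagrangian
foliation. Its normal bundle $N$ is the pullback of the tangent bundle of the
orbifold with charts $(z_1,\dots,z_n)$, and its tangent bundle is $N^*$. For a
Hermitian metric pulled back from this orbifold, the characteristic forms of $N$
of degree $4$ vanish on $f^{-1}(Y)$. As $c_2(X)=-2\,\mathrm{ch}_2(N)$ there, we get
$\int_Xc_2(X)\,e^{n-1}\kappa^{n-1}=0$ for a K\"ahler class $\kappa$. By
\eqref{fujiki}, this integral is a positive multiple of $q(e,\kappa)^{n-1}>0$, a
contradiction.
\end{proof}

\subsection{Gluing ruling curves with multiplicities}

\begin{proposition}\label{glue}
Let $X$ be a projective hyperk\"ahler manifold, and let $D_1\neq D_2$ be uniruled
prime divisors whose ruling curves have classes $R_1,R_2$. Let
$\beta=m_1R_1+m_2R_2$, where $m_1,m_2$ are integers with
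$$1\leq m_1\leq R_2\cdot D_1,\qquad 1\leq m_2\leq R_1\cdot D_2 .$$
Let $\mathcal X\to S$ be the family over a small ball $S\subset\Def(X,\beta)$
centred at $X$. Then $\mathcal Z_\beta$ has a component of codimension one in
$\mathcal X$ which contains $D_1$.
\end{proposition}

\begin{proof}
{\bf Step 1: a compact curve $C$.}
Let $\nu_i\colon P_i\to D_i$ and $\tau_i\colon P_i\to T_i$ be as in Section 2. Fix
a countable algebraically closed field over which everything is defined. Call a
point of a variety {\em generic} if it lies on no proper subvariety defined over
this field.

Let $Q$ be a component of $P_1\times_XP_2$ which dominates $T_1$. The $2$-forms of
$T_1$ and $T_2$ have the same pullback to $Q$. Hence $Q$ dominates $T_2$, and the
general fibres of the two maps $Q\to T_i$ have the same tangent spaces. Since
$D_1\neq D_2$, the image of $Q$ in $P_i$ is generically finite over $T_i$. So a
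component of a general fibre of $Q\to T_1$ maps to a point in both $P_1$ and
$P_2$, and $Q$ is generically finite over both $T_i$. Consequently:
\begin{quote}
$(*)$ Over a generic point of $T_1$ there are finitely many points of
$P_1\times_XP_2$, and they lie over generic points of $T_2$. The same holds with
the indices exchanged.
\end{quote}

Take a generic point $x\in D_1$, and let $c_0$ be the ruling curve through it.
Near $x$, the set $Z_\beta(X)$ is contained in $D_1$. By Mumford's bound, the fibre
of $\Pi_\beta(X)$ over $x$ has dimension at most one. Let $C$ be the union of this
fibre, of $c_0$, of the ruling curves of $D_2$ meeting $c_0$, and of the ruling
curves of $D_1$ meeting those. By $(*)$, $C$ is a compact curve. Let $C_i\subset C$
be the union of the components which are generic ruling curves of $D_i$. The set
$C_1\cap C_2$ is finite and does not contain $x$.

\medskip\noindent{\bf Step 2: deforming a neighbourhood of $C$.}
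Near each $p\in C_1\cap C_2$ choose fibrewise Darboux coordinates $z\in\C^{2n}$
on the Kuranishi family, centred at $p$. Take $r$ so small that the balls
$|z|\leq2r$ are disjoint, avoid $x$, and meet $C$ only in its branches at the
centres, which are disjoint away from the centres. Let $\mathcal U$ be a thin
neighbourhood of $C$ in the Kuranishi family. Its intersection with the shells
$r\leq|z|\leq2r$ splits into two disjoint parts, closed in $\mathcal U$: a part
$\mathcal A$ around $C_1$, and a part around the other components of $C$.

Let $\chi(|z|)$ be a smooth function equal to $0$ on a neighbourhood of
$\{|z|\leq r\}$ and to $1$ on a neighbourhood of $\{|z|\geq 2r\}$. For $\epsilon$ in a
small ball $\mathcal E\subset\C^{2n}$ put $\Phi_\epsilon(z)=z+\chi\epsilon$. Change
the complex structure of $\mathcal U\times\mathcal E$ along
$\mathcal A\times\mathcal E$ by taking $\Phi_\epsilon(z)$, instead of $z$, as
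fibrewise Darboux coordinates. Where $\chi$ is constant this changes nothing. We
obtain a holomorphic family of symplectic manifolds $U_{t,\epsilon}$ over
$\Def(X)\times\mathcal E$, with $U_{t,0}$ open in $X_t$. The new symplectic form
differs from $\sigma_t$ by the exact form $-d\bigl(\sigma(\epsilon,z)\,d\chi\bigr)$,
whose primitive is supported in $\mathcal A$. Therefore stable maps to
$U_{t,\epsilon}$ with class $\beta$ in $H_2(X_t)$ exist only for
$t\in\Def(X,\beta)$.

Holomorphic maps $\PP^1\to X$ close to a component of $C_2$ remain holomorphic in
$U_{0,\epsilon}$. A map $f$ close to a component of $C_1$ gives a holomorphic map
$f^\epsilon$ to $U_{0,\epsilon}$, equal to $\Phi_\epsilon^{-1}(f+\epsilon)$ in the
balls and to $f$ outside. In both cases this identifies the local deformation
spaces in $X$ and in $U_{0,\epsilon}$. In the inner balls $|z|<r$ we have
$f^\epsilon=f+\epsilon$. Thus the first family of ruling curves has been
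translated relative to the second.

\medskip\noindent{\bf Step 3: trees with transversal nodes.}
Let $f_\tau$ be the ruling curve of $D_1$ with parameter $\tau$ close to that of
$c_0$. By Sard's theorem, for almost all such $\tau$ and small $\epsilon$, the curve
$f_\tau^\epsilon$ meets $D_2$ in the inner balls transversally, at $R_1\cdot D_2$
distinct points of $\PP^1$, and $\nu_2$ is an isomorphism over their images. Through
each of them passes a ruling curve of $D_2$ close to a component of $C_2$. At such
a point $T D_2$ is the $\sigma$-orthogonal of that curve, so the tangent vectors
$v_1,v_2$ of the two curves satisfy
\begin{equation}\label{transv}
\sigma(v_1,v_2)\neq0 .
\end{equation}
Likewise, for almost all $(\tau',\epsilon)$, a ruling curve of $D_2$ with parameter
$\tau'$, close to one meeting $c_0$, meets the translate $D_1+\epsilon$ in
$R_2\cdot D_1$ distinct points with the same properties.

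These two conditions can be imposed together. Indeed, at a pair of points of
$P_1\times P_2$ lying over $p$, the two maps
$(\tau_i,\nu_2-\nu_1)\colon P_1\times P_2\to T_i\times\C^{2n}$ are finite germs by
$(*)$. Source and target have dimension $4n-2$, so images and preimages of null
sets are null.

For almost all $(\tau,\epsilon)$ we can therefore attach $m_2$ curves of the second
family to $f^\epsilon_\tau$, and $m_1-1$ further curves of the first family to one of
these, all at distinct points. The result is a stable map $f$ to $U_{0,\epsilon}$ of
class $\beta$, without contracted components, which satisfies \eqref{transv} at
every node. We call $f_\tau^\epsilon$ its root.

No node of $f$ can be smoothed inside $U_{0,\epsilon}$. Otherwise there is a family
of stable maps over a disc with coordinate $s$, whose total surface has local
equation $uv=s^m$ at that node. The pullback of $\sigma$ to this surface is zero,
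because $\PP^1$ has no holomorphic $1$-forms. Near the node this pullback is
$$a_0\,du\wedge dv+a_1\,du\wedge ds+a_2\,dv\wedge ds
=(m\,a_0s^{m-1}+a_1u-a_2v)\,\frac{du}{u}\wedge ds,$$
with $a_i$ holomorphic and $a_0(0)\neq0$ by \eqref{transv}. Setting $u=v=0$ gives
$s^{m-1}=0$ in $\C\{s\}/(s^m)$, which is false.

So in a small deformation of $f$ inside $U_{0,\epsilon}$ all nodes persist, and each
component stays in its family. If the root is fixed, then by transversality the
other components are fixed too.

\medskip\noindent{\bf Step 4: return to $\epsilon=0$.}
Choose a holomorphic map $g$ from a small neighbourhood of $x$ in $\mathcal U$ to
$\C^{2n-1}$ which restricts to a chart of $D_1$ centred at $x$. Let $\mathcal M$ be
the space of stable maps of class $\beta$ to the $U_{t,\epsilon}$, with one marked
point mapping to this neighbourhood. Evaluating $g$ at the marked point gives
$$\Psi\colon\mathcal M\to S\times\mathcal E\times\C^{2n-1}.$$
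By the dimension estimate, at every point $\mathcal M$ has at least the dimension
of the target. By the choice of $x$ and $C$, the fibre $\Psi^{-1}(0)$ is the set of
all pointed stable maps to $X$ of class $\beta$ which send the marked point to $x$.
It is compact. Hence $\Psi$ restricts to a proper map from a neighbourhood
$\mathcal M'$ of this fibre to a ball around $0$.

Mark each tree of Step 3 at a point of its root. Let the root tend to $c_0$, the
marked point to $x$, and $\epsilon$ to $0$. The trees have bounded area and their
images approach $C$, so by Gromov compactness they eventually lie in $\mathcal M'$.
The value of $g$ determines the root and the marked point. So by Step 3 such a tree
is isolated in its fibre of $\Psi$. The analytic set $\Psi(\mathcal M')$ therefore
has full dimension, and it is the whole ball.

Restricting to $\epsilon=0$, we find $\dim_x\mathcal Z_\beta\geq\dim S+2n-1$. So
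$\mathcal Z_\beta$ has a component of codimension one through $x$. Its central fibre
is a divisor which lies in $D_1$ near $x$, hence contains $D_1$.
\end{proof}

\subsection{A maximum principle for $b_2=4$}\label{s:metric}

In this subsection and the next, $b_2=4$ and $V$ is anisotropic. Let $\HH$ be one
sheet of $\{a\in V_\R\mid q(a)=-1\}$, a hyperbolic $3$-space. The group
$\Gamma=\Mon\cap SO_0(V_\R)$ acts on $\HH$ cocompactly, by Theorem
\ref{torelli}(c) and \cite{BHC}.

A hyperk\"ahler structure on a member of $\fM$, with K\"ahler forms
$\omega_1,\omega_2,\omega_3$ normalized by $q([\omega_i])=1$, gives an orthonormal
frame $(w_1,w_2,w_3,a)$ with $w_i=[\omega_i]$ and $a\in\HH$. All these frames have
the same orientation. Let $\Delta\subset\HH$ be the set of points $a$ which do not
arise in this way. It is closed and $\Gamma$-invariant. By hyperk\"ahler rotation,
Theorem \ref{torelli}(a) and Yau's theorem, every oriented frame with
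$a\notin\Delta$ comes from a hyperk\"ahler structure, unique up to isomorphism.

The period of $X$ amounts to the geodesic $\HH\cap H^{1,1}(X,\R)$, oriented by
$w_1$. The rays of the positive cone correspond to the points of this geodesic, by
orthogonality. It follows that the K\"ahler cone corresponds to a connected
component $J(X)$ of the complement of $\Delta$ in the geodesic, and that each
component occurs for exactly one $X\in\fM$. The points of $\Delta$ are proportional
to rational vectors. Indeed, through any other point there is a geodesic with
$\NS(X)=0$, and then $J(X)$ is the whole geodesic by Theorem \ref{torelli}(b). In the
language of \cite{AV}, $\Delta$ is the set of MBM classes. Theorem \ref{C} says that
$\Delta\neq\emptyset$.

The idea of looking for a Laplace equation on the moduli space was suggested by the
equations for four-point functions of K3 sigma models in \cite{LSWY,LSSWY}. We use
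no result from these papers.

\begin{proof}[Proof of Theorem \ref{C}]
Suppose that $\Delta=\emptyset$. Over a small open set of frames, the hyperk\"ahler
structures form a smooth family. We work on its total space. Forms, $d$ and
$\nabla$ are taken along the fibres. Vector fields which project to the base act on
such forms by Lie derivative. One which annihilates $\omega_1,\omega_2,\omega_3$ is
vertical and holomorphic, hence zero. Our conventions are
$\omega_i=g(I_i\cdot,\cdot)$ and $I_1I_2=I_3$. Let $\alpha$ be the harmonic form in
the class $a$.

Consider the flow of frames with $\dot w_i=a$, $\dot a=w_i$ and the other two
vectors fixed. Along it the period of $I_i$ is constant, so the family of complex
manifolds is canonically trivial. This lifts the flow to a vector field $\xi_i$
preserving $I_i$ and $\omega_j$ for $j\neq i$. It preserves the volume form as well.
So the closed $(1,1)$-form $\xi_i\omega_i$ is primitive, hence harmonic, hence equal
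to $\alpha$.

Next, $\xi_i\alpha=\omega_i+dd^c_i\phi_i$ for a unique function $\phi_i$ with
fibrewise mean zero. Differentiating $\alpha\wedge\omega_i^{2n-1}=0$ along $\xi_i$
expresses the Laplacian of $\phi_i$ as an affine function of $|\alpha|^2$, with
coefficients depending only on $n$. Thus $\phi_1=\phi_2=\phi_3=:\phi$. Put
$\theta_i=d_i^c\phi=\iota_{\nabla\phi}\omega_i$ and $Y_i=I_i\nabla\phi$. Then
\begin{gather}
\xi_i\omega_j=\delta_{ij}\alpha,\qquad \xi_i\alpha=\omega_i+d\theta_i,\label{e1}\\
\iota_{Y_3}\omega_1=-\theta_2,\qquad\iota_{Y_3}\omega_2=\theta_1,\qquad
\iota_{Y_3}\omega_3=-d\phi .\label{e2}
\end{gather}
Here and below, formulas remain true under cyclic permutations of the indices.

Let $\varrho_3$ be the vector field which fixes the metric and rotates the forms by
$\varrho_3\omega_1=-\omega_2$, $\varrho_3\omega_2=\omega_1$, $\varrho_3\omega_3=0$.
It annihilates $\alpha$, $\phi$ and $\theta_3$. Comparing the actions on the
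$\omega_j$ by means of \eqref{e1} and \eqref{e2}, we get
$$[\xi_1,\xi_2]=\varrho_3+Y_3,\qquad[\xi_3,\varrho_3]=0 .$$
The Jacobi identity now gives $\sum_k[\xi_k,Y_k]=0$. Apply $\xi_k$ to
$\iota_{Y_k}\omega_3$ and sum over $k$. This gives
$$d(\xi_3\phi)=\xi_1\theta_2-\xi_2\theta_1-\iota_{Y_3}\alpha .$$
Apply $\xi_3$ to this identity and sum over cyclic permutations:
$$d\sum_k\xi_k^2\phi
=\sum_k\Bigl(L_{Y_k}\theta_k-\iota_{Y_k}(\omega_k+d\theta_k)\Bigr)
=\sum_k\Bigl(d\bigl(\theta_k(Y_k)\bigr)+d\phi\Bigr).$$
Since $\theta_k(Y_k)=|\nabla\phi|^2$, we conclude that
\begin{equation}\label{pde}
(\xi_1^2+\xi_2^2+\xi_3^2)\phi-3\phi-3|\nabla\phi|^2
\quad\text{is constant on each fibre.}
\end{equation}

The oscillation $\max\phi-\min\phi$ on a fibre depends only on $a$. It is a
continuous $\Gamma$-invariant function on $\HH$, so it attains a maximum. In a fibre
where it does, let $p$ and $p'$ be points where $\phi$ is largest and smallest.
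Moving both points by the flow of $\xi_k$ shows that
$\xi_k^2\phi(p)-\xi_k^2\phi(p')\leq0$. As $\nabla\phi$ vanishes at $p$ and $p'$,
\eqref{pde} gives $\phi(p)-\phi(p')\leq0$. Hence $\phi\equiv0$ on every fibre.

By \eqref{e1}, the flow of $\xi_1$ now takes $\omega_1$ to
$\cosh t\,\omega_1+\sinh t\,\alpha$, with constant volume form. So the eigenvalues
$\lambda_j$ of $\alpha$ with respect to $\omega_1$ satisfy
$\prod_j(1+\lambda_js)=(1-s^2)^n$, and they are $\pm1$. Thus the closed form
$\alpha$ is the fundamental form of an orthogonal almost complex structure. By
Sekigawa's theorem \cite{Sek}, a compact almost K\"ahler Einstein manifold of
non-negative scalar curvature is K\"ahler. So $\alpha$ is parallel. This is
impossible, because the holonomy is $Sp(n)$ and the parallel $2$-forms are spanned
by the $\omega_i$.
\end{proof}

\subsection{From walls to divisors}\label{s:walls}

The contractions given by points of $\Delta$ may all be small. We show that
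smoothing a union of two extremal curves produces a divisor nevertheless.

\begin{lemma}\label{visible}
The set $\Delta$ is discrete. For $z\in\Delta$ there are infinitely many
$\gamma\in\Gamma$ such that the open segment from $\gamma z$ to $z$ avoids $\Delta$.
\end{lemma}

\begin{proof}
Suppose that distinct points $z_j\in\Delta$ converge to $y$. Take an oriented
geodesic through $y$, and $X^+,X^-\in\fM$ whose intervals lie on it on opposite
sides of $y$. Identify their Kuranishi bases with one ball $S$ in the period domain.
For very general $s\in S$ the marked manifolds $X^+_s$ and $X^-_s$ are isomorphic.
The relative cycle space of the products $X_s^+\times X_s^-$ has countably many
components, each proper over $S$. The graphs of marked isomorphisms form a Zariski
open subset with discrete fibres over $S$. So some component of dimension $\dim S$
maps onto $S$ and consists generically of such graphs. Hence $X_s^+\cong X_s^-$ as
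marked manifolds outside a proper analytic subset of $S$. But this fails for $s$
near the centre on each of the curves $S\cap z_j^\perp$ with $j$ large, since $z_j$
separates the two intervals. These curves accumulate at the centre, a contradiction.

Being discrete and $\Gamma$-invariant, $\Delta$ is uniformly discrete. Consider the
$\gamma$ with $d(z,\gamma z)\leq r$. Their number is at least a constant times
$e^{2r}$. If the open segment from $\gamma z$ to $z$ meets $\Delta$, then, after
possibly replacing $\gamma$ by $\gamma^{-1}$, it contains some $y\in\Delta$ with
$d(z,y)\leq r/2$. There are $O(e^r)$ such $y$, and $O(r)$ possible $\gamma$ for each.
Since $re^r=o(e^{2r})$, the second claim follows.
\end{proof}

Fix $z\in\Delta$, and let $\cW$ be the set of $X\in\fM$ whose oriented interval
$J(X)$ ends at $z$. By Lemma \ref{visible}, the period map identifies $\cW$ with the
conic of periods orthogonal to $z$. By Theorem \ref{torelli}(b), each $X\in\cW$ has
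a rational curve with class in the extremal ray $\R_{>0}z$. Let $R$ be the smallest
such class occurring on a projective $X\in\cW$. We call stable maps of class $R$
{\em $R$-curves}, and put $E=Z_R(X)$.

Let $X\in\cW$ be projective, and let $\pi$ be the birational contraction of the ray
$\R_{>0}z$, given by the base point free theorem. The $R$-curves on $X$ are
irreducible. By bend-and-break, only finitely many pass through two distinct points.
So by Mumford's bound and the dimension estimate, their space has pure dimension
$2n-2$. The estimate then shows that they deform along $\cW$, so they exist on every
member of $\cW$.

If a component $Z$ of $E$ has codimension $k$ in $X$, then the $R$-curves through
its general point sweep out a subset of dimension at least $k$. Hence
$\dim\pi(Z)\leq2n-2k$. For any subvariety $W\subset X$, the form $\sigma|_W$ is
generically the pullback of a form on $\pi(W)$ \cite[Lemma 2.9]{Kal}. Since
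$\sigma|_Z$ has rank at least $2n-2k$, we get
\begin{equation}\label{dimB}
\dim\pi(Z)=\operatorname{rk}\sigma|_Z=2n-2k .
\end{equation}

Now let $J(X)$ be the segment from $\gamma z$ to $z$, with $\gamma$ as in Lemma
\ref{visible}. Then $X$ is projective. Both $X$ and $\bar X$ belong to $\cW$, the
latter after changing the marking by $\gamma^{-1}$. The cone of curves of $X$ is
spanned by $R_1=-\gamma R$ and $R_2=R$. Write $\pi_i$ and $E_i=Z_{R_i}(X)$ for the
corresponding contractions and loci. The map $(\pi_1,\pi_2)$ contracts no curve, so
it is finite.

\begin{lemma}\label{meet}
One can choose $\gamma$ so that $E_1\cap E_2$ has a component $W$ whose very general
point $w$ has the following properties.
\begin{enumerate}
\item[(i)] No rational curve in $\pi_1(E_1)$ passes through $\pi_1(w)$.
\item[(ii)] The fibres of $\pi_1|_W$ and $\pi_2|_W$ through $w$ are finite.
\end{enumerate}
\end{lemma}

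\begin{proof}
Locally over the compact curve $\cW$, the loci $E$ form an analytic family. So
outside a finite subset of $\cW$, the codimension $k$ of $E$ is constant, and the
class $\zeta\in H^{2k}(X,\R)$ of the union of its components of codimension $k$ is
locally constant. Discarding finitely many $\gamma$, we may assume that $X$ and
$\bar X$ avoid this finite subset. This gives classes $\zeta^1,\zeta^2$ supported on
$E_1,E_2$. Normalize $[\sigma]=w_2+\sqrt{-1}\,w_3$ and put
$\langle x,y\rangle=\int_X xy\,(\sigma\bar\sigma)^{n-k}$. We claim that
$\langle\zeta^1,\zeta^2\rangle\neq0$ when $d=d(z,\gamma z)$ is large.

By \cite{V1,LL}, $\mathfrak{so}(V_\R)$ acts on the cohomology ring by derivations,
compatibly with parallel transport. The Hodge decomposition of $X$ is the eigenspace
decomposition for the rotation of its period plane. The class $\zeta$ stays of type
$(k,k)$ along $\cW$, so it is annihilated by $\mathfrak{so}(z^\perp)$.

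Let $g_t$ be the translation along the geodesic of $X$. Over $\C$, its generator is
conjugate to the operator acting by $(p-q)/2$ on $H^{p,q}$. Hence
$H^{2k}(X,\R)=\bigoplus_{|j|\leq k}H_j$, where $g_t=e^{jt}$ on $H_j$. As
$h^{2k,0}=1$, we have $H_{\pm k}=\R e_\pm^k$, where $e_\pm=a\pm w_1$. The form
$\langle\ ,\ \rangle$ pairs $H_j$ with $H_{-j}$, and
$\langle e_+^k,e_-^k\rangle\neq0$ by \eqref{fujiki}. Let $\|\cdot\|_a$ be the
$L^2$-norm of harmonic forms for the metric given by $a\in J(X)$. It depends only on
the ring structure, the Hodge decomposition and the K\"ahler class. Hence
$$\|x\|_{g_ta}=\|g_{-t}x\|_a=e^{-jt}\|x\|_a\qquad(x\in H_j).$$

Let $a_2\in J(X)$ be at a small fixed distance from $z$. Rotations about $z$ fix
$\zeta$ and act transitively on $\cW$. So the norms $\|\zeta_j\|_{a_2}$ of the
components of $\zeta$, and the norms of the pairings $H_j\times H_{-j}\to\R$, do not
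depend on $X\in\cW$. Moreover $\zeta_{\pm k}\neq0$. Indeed, $e_\mp\cdot R\neq0$, so
$e_\mp$ is $\pi$-ample up to sign, and \eqref{dimB} gives
$\langle\zeta,e_\mp^k\rangle\neq0$. The same statements hold for $\zeta^1$ at the
point $a_1\in J(X)$ at the same distance from $\gamma z$. Therefore
$\langle\zeta^1_{-j},\zeta^2_j\rangle=O(e^{jd})$, and for $j=k$ its absolute value is
a positive constant times $e^{kd}$. This proves the claim.

By the claim, $\sigma$ has rank at least $2n-2k$ on some component $W$ of
$E_1\cap E_2$. It is pulled back from $\pi_i(W)$, and $\dim\pi_i(E_i)=2n-2k$ by
\eqref{dimB}. So $\pi_i(W)$ is a component of $\pi_i(E_i)$, and the tangent spaces to
the general fibres of $\pi_i|_W$ are the kernels of $\sigma|_W$, for both $i$. As
$(\pi_1,\pi_2)$ is finite, this gives (ii). Finally, $\sigma^{n-k}$ descends to a
non-zero rational top form on $\pi_1(W)$. It is regular on a resolution, because its
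pullback to a resolution of $W$ is regular. So $\pi_1(W)$ is not uniruled, which
gives (i).
\end{proof}

The next lemma is a variant of \cite[Theorem 4.4]{AV}.

\begin{lemma}\label{leaf}
Let $T$ be an irreducible compact family of stable maps to a projective
hyperk\"ahler manifold, with irreducible general member. Suppose that the pairs of
points on its members form a variety $\Pi$ of dimension $2n$. Let $k$ be the
codimension of $Z=p_1(\Pi)$. Then a general member of $T$ lies in a $k$-dimensional
component $F$ of a fibre of $p_1|_\Pi$, and any two points of $F$ lie on a member of
$T$ contained in $F$.
\end{lemma}

\begin{proof}
The variety $\Pi$ is irreducible, symmetric, and Lagrangian for
$p_1^*\sigma-p_2^*\sigma$. At a general point $(x,y)$, the kernel of $dp_1$ on its
tangent space is therefore $(T_yZ)^\perp\subset T_yZ$. So $\sigma|_Z$ has a null
foliation of rank $k$, and near $y$ the fibre $\Pi_x$ is a leaf. Let $F$ be the
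closure of this leaf. A general member $c$ of $T$ through $x$ and $y$ lies in
$\Pi_x$, hence in $F$. So $F$ is also the closure of the leaf through $x$. Since
$\Pi$ is tangent to the foliation in both factors, $F\times F\subset\Pi$. The
argument given for $c$ applies to all pairs in $F\times F$ near $(x,y)$. The pairs
lying on a member of $T$ contained in $F$ form a Zariski closed set, so this set is
$F\times F$.
\end{proof}

\begin{proposition}\label{aniso}
If $b_2=4$ and $V$ is anisotropic, then there is a ruled line on which $q>0$.
\end{proposition}

\begin{proof}
Take $X$ and $W$ from Lemma \ref{meet}, and put $\beta=R_1+R_2$. Since
$q(\beta,R_i)=|q(R)|(\cosh d-1)>0$, the class $\beta$ is ample. We show that
$\Q\beta$ is ruled.

Consider the stable maps $c=c_1\cup c_2$, where $c_i$ is an $R_i$-curve. Their space
is the fibre product over $X$ of two universal curves of dimension $2n-1$, so its
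components have dimension at least $2n-2$. Let $T_0$ be a component whose nodes sweep
out $W$, and let $\Pi^0$ be the variety of pairs $(x,y)\in c_1\times c_2$ with
$c\in T_0$. A general such pair determines the node up to finitely many choices,
because $(\pi_1,\pi_2)$ is finite. It then determines $c$ up to finitely many
choices, by bend-and-break. By Mumford's bound, $\dim T_0=2n-2$, and $\Pi^0$ is a
$2n$-dimensional component of $\Pi_\beta(X)$.

Moreover, $T_0$ is a component of the space of all stable maps to $X$. A larger
irreducible family would have irreducible general member. Its variety of pairs would
be irreducible and would contain $\Pi^0$, so it would equal $\Pi^0$. All its members
would then lie in $p_1(\Pi^0)\subset E_1$. In particular $c_2\subset E_1$, contrary
to (i).

Fix a very general $c\in T_0$, with node $w$, and a general pair
$(x,y)\in c_1\times c_2$. By the dimension estimate, $c$ deforms over the disc
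$\Def(X,\beta)$. Choose very general parameters $t_j\to0$, and general stable maps
$c^j$ to $X_{t_j}$ converging to $c$. They are irreducible, because $R_1$ is not of
type $(1,1)$ on $X_{t_j}$. By semicontinuity of fibre dimension, the two-point
evaluation map is quasi-finite near $(c,x,y)$. So Lemma \ref{leaf} applies to the
component containing $c^j$, and gives a variety $F_j\supset c^j$.

Suppose that $\Q\beta$ is not ruled. By Lemma \ref{spec}, $X_{t_j}$ has no uniruled
divisor, so $\dim F_j\geq2$. The family is projective. The $F_j$ have bounded degree,
since they are components of fibres of components of $\Pi_\beta(X_{t_j})$. Pass to a
subsequence converging to a cycle with support $F\subset X$. Then $c\subset F$, and
any two points of $F$ lie on a stable map of class $\beta$ with image in $F$.

Let $S_1\ni x$ and $S_2\ni y$ be components of $F$. Near $(x,y)$ we have
$F\times F\subset\Pi_\beta(X)=\Pi^0$. By (ii), the fibre of $\Pi^0$ over $x$ lies in
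finitely many fibres of $\pi_2$. So $\pi_2(S_2)=\pi_2(w)$, and likewise
$\pi_1(S_1)=\pi_1(w)$. In particular $S_1\cap S_2$ is finite. A general hyperplane
section of $F$ is connected, being a limit of hyperplane sections of irreducible
varieties of dimension at least $2$. Hence $F$ has a third component $S_3$.

Join a general point of $S_1$ to a general point of $S_3$ by a stable map of class
$\beta$ in $F$. One of its non-constant components lies in $S_1$, so it has class
$\lambda R_1$ with $\lambda\geq1$. Since $R_1,R_2$ span the cone of curves,
$\lambda=1$ and the rest is an $R_2$-curve. This curve lies in $S_3$ and meets $S_1$.
By the same argument with the indices exchanged, $S_3\subset E_1$. So $\pi_1$ maps
our $R_2$-curve to a rational curve in $\pi_1(E_1)$ through $\pi_1(w)$. This
contradicts (i).
\end{proof}

\subsection{Arbitrary polarizations}

We return to arbitrary $b_2\geq4$.

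\begin{lemma}\label{plane}
Let $h\in\Lambda$ with $q(h)>0$. There are primitive vectors
$v\in\Lambda\cap h^\perp$ with $-q(v)$ arbitrarily large, such that $h+rv$ and
$h-r'v$ span ruled lines for some rational $r,r'>0$.
\end{lemma}

\begin{proof}
First, every real isotropic line is a limit of ruled lines. If $V$ is isotropic, this
follows from Proposition \ref{isotropic}, since the rational points of the quadric
$q=0$ are dense in its real points. Otherwise $b_2=4$ by Meyer's theorem, and
Proposition \ref{aniso} gives a ruled line $\ell$. For a loxodromic
$\gamma\in\Gamma$, the lines $\gamma^j\ell$ converge to its attracting fixed point,
unless $\ell$ is orthogonal to the repelling one. Such pairs of fixed points are
dense in $\partial\HH\times\partial\HH$, which proves the assertion.

Choose a real isotropic line, not orthogonal to $h$, which spans with $h$ an
irrational plane. Let $\ell_j$ be ruled lines converging to it, and let $v_j$ be a
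primitive vector orthogonal to $h$ in $N_j=\Q h+\ell_j$. The lines $\R v_j$ converge
to a negative irrational line. Hence $q(v_j)\to-\infty$.

The two isotropic lines of $N_j\otimes\R$ are spanned by vectors $h\pm r_0v_j$. If
they are rational, they are ruled. If not, the lattice $N_j\cap\Lambda$ has an
isometry of infinite order, by Pell's equation. A power of it, extended by the
identity on $N_j^\perp$, lies in $\Mon$. Its positive and negative powers move
$\ell_j$ arbitrarily close to each of the two isotropic lines.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Let $\delta=|\Lambda^\vee/\Lambda|$ and $\mu=\delta\,q(h)$. Take $v$ from Lemma
\ref{plane} with $-q(v)\geq\mu^2$. Since $v$ is primitive,
\begin{equation}\label{denom}
sh+rv\in\Lambda^\vee\quad\Longrightarrow\quad\mu r\in\Z .
\end{equation}
By Theorem \ref{torelli} there is a projective $X\in\fM$ with
$\NS(X)_\Q=\Q h+\Q v$. Replacing $X$ by $\bar X$ if necessary, we may assume that $h$
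is in the positive cone.

We may also assume that $q(h,D)\geq0$ for all prime divisors $D\subset X$. This is
automatic if $q(D)\geq0$. The reflections in the other prime divisors generate a
subgroup of $\Mon$ fixing the period. An element of the orbit of $h$ which minimizes
the pairing with an ample class is non-negative on these divisors, and we change the
marking accordingly.

By Lemma \ref{plane}, $X$ carries uniruled divisors whose classes are multiples of
$h+rv$ and $h-r'v$. Pairing with $h$ shows that these multiples are positive. So
there are uniruled prime divisors $D_1$ and $D_2$ whose classes have, respectively,
positive and negative coefficient of $v$. Their ruling curves have classes
$$R_1=s_1h+r_1v,\qquad R_2=s_2h-r_2v,\qquad s_i\geq0,\quad r_i>0 .$$
By \eqref{denom}, $m_1=\mu r_2$ and $m_2=\mu r_1$ are positive integers, and
$$R_1\cdot D_2\geq\frac{r_1|q(v)|}{\mu}\geq m_2,\qquad
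R_2\cdot D_1\geq\frac{r_2|q(v)|}{\mu}\geq m_1 .$$
The class $\beta=m_1R_1+m_2R_2$ is a non-zero multiple of $h$. Proposition \ref{glue}
gives a component $\mathcal D\supset D_1$ of $\mathcal Z_\beta$ of codimension one,
over a ball in $\fM_{\Q h}$. By Lemma \ref{spec}, the line $\Q h$ is ruled. This
proves the first part of Theorem \ref{B}, and Theorem \ref{A}.

For the second part, write the sum of the classes of all uniruled prime divisors on a
very general deformation of $(M,h)$ as $mh$, with $0<m\leq\infty$. By the proof of
Lemma \ref{spec} and Theorem \ref{torelli}(d), $m$ does not depend on the very general
deformation chosen. The general fibre of $\mathcal D$ is reduced, so all its fibres
have class $m'h$ with $m'\leq m$. Since $h$ is non-negative on the prime divisors of
$X$, we get $q(h,D_1)\leq m\,q(h)$.

Let $u=sh+rv$ be the primitive vector on the ray of $D_1$. Then $0\leq s\leq m$ and
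$r\geq1/\mu$. If $q(u)<0$, the reflection in $u$ is integral, so $q(u)$ divides
$2\delta$. In every case
$$-2\delta\leq q(u)\leq m^2q(h)-|q(v)|/\mu^2 .$$
As $|q(v)|$ can be taken arbitrarily large, $m=\infty$.
\end{proof}

\begin{remark}
We do not prove the conjecture of \cite{KV} for $b_2=3$. Such a manifold would have
no deformation of Picard rank two, and its Ricci-flat metric would be rigid up to
scale, so neither the gluing nor the maximum principle applies. Throughout this paper
``rigid'' refers to the polarized manifold, whose deformation space has dimension
$b_2-3$.
\end{remark}

{\small
\begin{thebibliography}{LSSWY}

\bibitem[AV]{AV} E. Amerik, M. Verbitsky, {\em Rational curves on hyperk\"ahler
manifolds}, Int. Math. Res. Not. (2015); arXiv:1401.0479.

\bibitem[BMP]{BMP} P. Beri, G. Mongardi, G. Pacienza, {\em On the Zariski density of
rational curves on IHS manifolds}, arXiv:2502.09349.

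\bibitem[Ber]{Ber} V. Bertini, {\em Rational curves on O'Grady's tenfolds},
arXiv:2101.01029.

\bibitem[BHT]{BHT} F. Bogomolov, B. Hassett, Y. Tschinkel, {\em Constructing rational
curves on K3 surfaces}, Duke Math. J. 157 (2011).

\bibitem[BHC]{BHC} A. Borel, Harish-Chandra, {\em Arithmetic subgroups of algebraic
groups}, Ann. of Math. 75 (1962).

\bibitem[Bou]{Bou} S. Boucksom, {\em Le c\^one k\"ahl\'erien d'une vari\'et\'e
hyperk\"ahl\'erienne}, C. R. Acad. Sci. Paris 333 (2001).

\bibitem[CMP]{CMP} F. Charles, G. Mongardi, G. Pacienza, {\em Families of rational
curves on holomorphic symplectic varieties and applications to zero-cycles},
arXiv:1907.10970.

\bibitem[CGL]{CGL} X. Chen, F. Gounelas, C. Liedtke, {\em Curves on K3 surfaces},
Duke Math. J. 171 (2022).

\bibitem[Dem]{Dem} J.-P. Demailly, {\em Algebraic criteria for Kobayashi hyperbolic
projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

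\bibitem[EM]{EM} P. Engel, M. Mauri, {\em Hyperk\"ahler SYZ conjecture},
arXiv:2610.12277.

\bibitem[Fuj]{Fuj} A. Fujiki, {\em On the de Rham cohomology group of a compact
K\"ahler symplectic manifold}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[H1]{H1} D. Huybrechts, {\em Compact hyperk\"ahler manifolds: basic results},
Invent. Math. 135 (1999); erratum, 152 (2003).

\bibitem[H2]{H2} D. Huybrechts, {\em The K\"ahler cone of a compact hyperk\"ahler
manifold}, Math. Ann. 326 (2003).

\bibitem[HO]{HO} J.-M. Hwang, K. Oguiso, {\em Characteristic foliation on the
discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131
(2009); arXiv:0710.2376.

\bibitem[Kal]{Kal} D. Kaledin, {\em Symplectic singularities from the Poisson point of
view}, J. Reine Angew. Math. 600 (2006).

\bibitem[KV]{KV} L. Kamenova, M. Verbitsky, {\em Algebraic non-hyperbolicity of
hyperk\"ahler manifolds with Picard rank greater than one}, New York J. Math. 23 (2017).

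\bibitem[LSWY]{LSWY} Y.-H. Lin, S.-H. Shao, Y. Wang, X. Yin, {\em Supersymmetry
constraints and string theory on K3}, J. High Energy Phys. (2015).

\bibitem[LSSWY]{LSSWY} Y.-H. Lin, S.-H. Shao, D. Simmons-Duffin, Y. Wang, X. Yin,
{\em $\mathcal N=4$ superconformal bootstrap of the K3 CFT}, J. High Energy Phys. (2017).

\bibitem[LL]{LL} E. Looijenga, V. Lunts, {\em A Lie algebra attached to a projective
variety}, Invent. Math. 129 (1997).

\bibitem[Ma1]{Mar1} E. Markman, {\em A survey of Torelli and monodromy results for
holomorphic-symplectic varieties}, Springer Proc. Math. 8 (2011).

\bibitem[Ma2]{Mar2} E. Markman, {\em Prime exceptional divisors on holomorphic
symplectic varieties and monodromy reflections}, Kyoto J. Math. 53 (2013).

\bibitem[MP1]{MP1} G. Mongardi, G. Pacienza, {\em Polarized parallel transport and
uniruled divisors on deformations of generalized Kummer varieties}, arXiv:1605.02302.

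\bibitem[MP2]{MP2} G. Mongardi, G. Pacienza, {\em Regenerations and applications},
preprint (2023).

\bibitem[MM]{MM} S. Mori, S. Mukai, {\em The uniruledness of the moduli space of curves
of genus 11}, Lecture Notes in Math. 1016 (1983).

\bibitem[Mum]{Mum} D. Mumford, {\em Rational equivalence of 0-cycles on surfaces},
J. Math. Kyoto Univ. 9 (1969).

\bibitem[OAI]{OAI} OpenAI, {\em The strong hyperk\"ahler SYZ conjecture}, preprint
(2026), github.com/openai/math.

\bibitem[Ran]{Ran} Z. Ran, {\em Hodge theory and deformations of maps}, Compositio
Math. 97 (1995).

\bibitem[Sek]{Sek} K. Sekigawa, {\em On some compact Einstein almost K\"ahler
manifolds}, J. Math. Soc. Japan 39 (1987).

\bibitem[V1]{V1} M. Verbitsky, {\em Cohomology of compact hyperk\"ahler manifolds and
its applications}, Geom. Funct. Anal. 6 (1996).

\bibitem[V2]{V2} M. Verbitsky, {\em Mapping class group and a global Torelli theorem for
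hyperk\"ahler manifolds}, Duke Math. J. 162 (2013); errata, 169 (2020).

\bibitem[V3]{V3} M. Verbitsky, {\em Ergodic complex structures on hyperk\"ahler
manifolds}, Acta Math. 215 (2015).

\end{thebibliography}
}

\end{document}
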